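\documentclass{scrartcl}
\usepackage{amssymb,amsmath,hyperref}
\newcommand{\bbbc}{\mathbb{C}}
\newcommand{\bbbr}{\mathbb{R}}
\newcommand{\bbbz}{\mathbb{Z}}
\newcommand{\Idx}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\lel}{\preccurlyeq}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\emph{Proof.}}{\hfill$\Box$\medskip}
\allowdisplaybreaks
\title{Directional sweeping for high-frequency scattering
       by Lipschitz obstacles in quasi-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
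\maketitle

\begin{abstract}
Directional $\mathcal{H}^2$-matrices apply a three-dimensional Helmholtz
boundary element matrix in $\mathcal{O}(\kappa^2\log^C\kappa)$ operations,
where $\kappa$ is the wave number.
The published bounds for \emph{solving} a scattering problem are larger by a
power of $\kappa$, and they need convexity or a related condition.

We show that the problem of a thin absorbing layer around an arbitrary
two-dimensional set can be solved in $\mathcal{O}(\kappa^2\log^C\kappa)$
operations, because it splits into $27$ almost triangular systems.

The main consequence concerns \emph{every} sound-soft or sound-hard Lipschitz
obstacle, trapping or not: for all incident wave vectors outside a set of
density zero, the far field can be computed to accuracy $\epsilon$ in
$\kappa^2(\log\kappa/\epsilon)^C$ operations.

The layer also yields a preconditioner.
For sound-soft piecewise smooth obstacles whose resolvent is at most
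polylogarithmically worse than in the nontrapping case, such as star-shaped
polyhedra, it solves a Galerkin system in quasi-linear time for every large
wave number and every right-hand side.
\end{abstract}

% ============================================================
\section{Introduction}

Let $\Omega\subseteq\bbbr^3$ be a bounded Lipschitz open set with connected
exterior, and let $k\in\bbbr^3$ be a wave vector of length $\kappa$.
We are looking for the total field $u_k$ with
\begin{equation}\label{eq:scattering}
  \Delta u_k+\kappa^2u_k=0 \text{ outside } \Omega,\qquad
  u_k(x)=e^{ik\cdot x}+\frac{e^{i\kappa|x|}}{|x|}
         \Big(u_k^\infty\big(\tfrac{x}{|x|}\big)+o(1)\Big)
  \text{ as } |x|\to\infty,
\end{equation}
and with either $u_k=0$ (sound-soft) or $\partial_nu_k=0$ (sound-hard) on
$\partial\Omega$.
The function $u_k^\infty\in L^2(S^2)$ is the far-field pattern.
Boundary element methods turn this problem into a dense linear system with
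$n\gtrsim\kappa^2$ unknowns.

\emph{Fast multipole} \cite{RO93} and \emph{directional methods}
\cite{ENYI07,MESCDA12,BEKUVE15} multiply by the matrix of this system in
quasi-linear time.
B\"orm \cite{BO15} analyzes their algebraic form, the directional
$\mathcal{H}^2$-matrices ($\mathcal{DH}^2$-matrices), gives a compression
algorithm of quadratic complexity, and proposes the format as a basis for
preconditioners.
The approximation error is analyzed in \cite{BOME17}.
The question behind this work is whether the scattering problem can be
solved about as fast as the matrix can be applied.

For \emph{Krylov methods}, the best bounds we know are due to Galkowski,
M\"uller and Spence \cite{GAMUSP19} and concern the sound-soft case:
$\mathcal{O}(\kappa^{1/3})$ steps suffice for analytic obstacles with
positive curvature, and $\mathcal{O}(\kappa^{1/2}\log\kappa)$ steps for
piecewise smooth obstacles that are star-shaped with respect to a ball.
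The total work is then $\kappa^{7/3}$ and $\kappa^{5/2}$, up to logarithms.
Under strong trapping, the iteration counts also grow algebraically
\cite{MAGASPSP22}.

\emph{Analytic and directional preconditioners} \cite{ANDA07,YI14} and
\emph{butterfly factorizations} \cite{GULIHUMI17} perform well in
experiments, but we know of no proof that they lead to quasi-linear
complexity for general obstacles.

We prove two results of this kind.
The first, Theorem~\ref{th:lipschitz}, needs no assumption beyond Lipschitz
regularity and covers both boundary conditions.
It computes $u_k^\infty$ to accuracy $\epsilon$ in
$\kappa^2(\log\kappa/\epsilon)^C$ operations, unless $k$ belongs to a set of
density zero.
The second, Theorem~\ref{th:piecewise}, has no exceptional set.
It solves a Galerkin system for sound-soft obstacles with edges and corners
to any algebraic accuracy, with work that depends polynomially on the
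normalized resolvent bound.

Both rest on one construction.
Boundary element matrices have large norms because of waves that travel along
the surface.
We damp these waves by an absorbing layer that varies on the scale of
$\log\kappa$ wavelengths.
Whatever the shape of this layer, a wave is absorbed before the layer can
turn it by a fixed angle.
The layer problem therefore decouples into finitely many cones of
directions, and in each cone it can be solved by forward substitution with
$\mathcal{DH}^2$-matrix blocks.
No inverse has to be compressed.

Several ingredients have a history.
Absorption is the basis of shifted Laplace preconditioners \cite{ERVUOO04}.
Triangular splittings are used for scattering by rough surfaces
\cite{KABR96} and in sweeping preconditioners \cite{ENYI11}.
We pass to a lattice as in the precorrected FFT \cite{PHWH97}, apply the
conjugation argument of Combes and Thomas \cite{COTH73} in the frequency
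variable, and use multipliers in the manner of Morawetz \cite{MO75} and
duality in the manner of Schatz \cite{SC74}.

Section~\ref{se:lattice} reduces boundary element matrices to a convolution
on a lattice.
Section~\ref{se:layer} contains the fast solver for the absorbing layer, and
Section~\ref{se:lipschitz} applies it to Lipschitz obstacles.
Section~\ref{se:precond} turns it into a preconditioner for undamped
systems, and Section~\ref{se:piecewise} proves the stability estimate that
this preconditioner needs on piecewise smooth surfaces.

Throughout, we count operations in exact arithmetic.
An elementary function, a single Galerkin entry, and the integral of a basis
function against a polynomial or plane wave each count as one operation, so
quadrature is not our subject.

% ============================================================
\section{Lattice approximation}
\label{se:lattice}

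We multiply all lengths by $\kappa$, so that the wave number becomes one,
and let
\begin{equation}\label{eq:kernel}
  g(x):=\frac{e^{i|x|}}{4\pi|x|},\qquad \G s:=g*s,\qquad\text{noting}\quad
  \im g(x)=\frac{1}{16\pi^2}\int_{S^2}e^{ix\cdot\xi}\,d\xi.
\end{equation}
All approximations are controlled by the order
$m:=\lceil C_0\log\kappa\rceil$, where $C_0\geq1$ is fixed and $\kappa$ is
sufficiently large.
The letter $C$ denotes constants that may depend on the geometry and the
shape regularity of meshes, but not on $\kappa$ or $C_0$.
We write $a\lesssim b$ for $a\leq Cb$ and $a\lel b$ for $a\leq m^Cb$.
A quantity is \emph{negligible} if its norm is at most $\kappa^Ce^{-m/C}$.
By choosing $C_0$, we can make it smaller than any prescribed power of
$1/\kappa$.
Vectors and matrices carry the Euclidean and the spectral norm, and
$\langle\cdot,\cdot\rangle$ is conjugate-linear in the second argument.

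Let $Z\subseteq\bbbz^3$ be a set of diameter $\lesssim\kappa$.
We assume only that it is at most two-dimensional:
for all closed balls $\Ball(x,R)$ and all $1\leq r\leq R$,
\begin{equation}\label{eq:cover}
  Z\cap\Ball(x,R)\text{ can be covered by }C(R/r)^2\text{ balls of radius }r.
\end{equation}
The lattice points within distance $2m^2$ of $Z$ then satisfy
(\ref{eq:cover}) with $m^C$ in place of $C$.
Our vectors live on
\begin{equation*}
  \hZ:=\{z\in\bbbz^3 : \dist(z,Z)\leq m^2\},\qquad \#\hZ\lel\kappa^2.
\end{equation*}
Let $\beta_z$ be the multiple of the indicator function of $\Ball(z,1/2)$
for which the mean value property $\int\beta_zv=v(z)$ holds for solutions of
$\Delta v+v=0$.
We set
\begin{equation*}
  Jf:=\sum_zf_z\beta_z,\qquad J^Tv:=\Big(\int\beta_zv\Big)_z,\qquad
  H:=J^T\G J.
\end{equation*}
The matrix $H$ is a bounded, even convolution kernel with $H(z)=g(z)$ for
$z\neq0$ and $\im H(z)=\im g(z)$ for all $z\in\bbbz^3$.

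\begin{lemma}[Fast summation]
\label{le:summation}
Let $1\leq\ell\lesssim\kappa$, and let $Z'$ be a set of diameter $\lel\ell$
consisting of lattice points within distance $2m^2$ of $Z$.
Up to a negligible error, $H|_{Z'\times Z'}$ is a $\mathcal{DH}^2$-matrix
that can be set up and applied in $\lel\ell^2$ operations.
\end{lemma}
\begin{proof}
This is the construction of \cite{BO15} with dyadic cubes as clusters.
Two cubes of side $r\geq1$ are admissible if their distance exceeds a fixed
multiple of $r^2$, and their directions form a $1/r$-net of $S^2$.
For this setting, it is proven in \cite{BOME17} that nested directional
Chebyshev interpolation of degree $m$ approximates $g$ on admissible blocks
with an error $\lesssim e^{-m/C}$, once $m$ exceeds a multiple of the
logarithm of the number of levels.
The rank is $(m+1)^3$.

By (\ref{eq:cover}), there are $\lel(\ell/r)^2$ clusters of side $r$.
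Each has $\lesssim r^2$ directions.
It appears in $\lel r^2$ blocks, since its partners lie within distance
$\lesssim r^2$.
Each of the $\lesssim m$ levels therefore has $\lel\ell^2$ transfer,
coupling and nearfield matrices.
\end{proof}

\begin{definition}[Boundary element matrix]
\label{de:matrix}
Let $1\leq Q\leq\kappa$.
For each $i$ in an index set $\Idx$, let $z_i\in Z$, and let
$\varphi_i,\psi_i\in H^{-2}(\bbbr^3)$ have norm at most $Q$ and support in
$\Ball(z_i,2)$.
Assume that each point of $Z$ occurs at most $Q$ times.
We call $A\in\bbbc^{\Idx\times\Idx}$ a \emph{boundary element matrix} if
\begin{equation*}
  |a_{ij}|\leq Q \text{ for all } i,j\in\Idx,\qquad
  a_{ij}=\psi_i(\G\varphi_j) \text{ if } |z_i-z_j|>4.
\end{equation*}
We write $\Phi x:=\sum_ix_i\varphi_i$ and $\Psi^Tv:=(\psi_i(v))_{i\in\Idx}$.
\end{definition}

This covers the usual single layer, double layer, hypersingular and combined
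field matrices.

\begin{lemma}[Lattice interpolation]
\label{le:lattice}
There are $X,Y\in\bbbc^{\hZ\times\Idx}$, with $i$-th columns supported in
$z_i+[-m,m]^3$, such that $X$, $Y$ and
\begin{equation*}
  A_0:=A-X^THY,\qquad \Psi^T\G J-X^TH,\qquad J^T\G\Phi-HY
\end{equation*}
have norms $\lel Q^C$.
Up to negligible errors, these five matrices can be set up and applied in
$\lel Q^C\kappa^2$ operations.
\end{lemma}
\begin{proof}
We obtain the $i$-th columns of $X$ and $Y$ by applying $\psi_i$ and
$\varphi_i$ to the tensor Lagrange polynomials for the lattice points in
$z_i+[-m,m]^3$.

Consider the nodes $-m,\ldots,m$ and a complex $t$ with $|t|\leq3$.
The node polynomial is bounded at $t$ by
$\prod_j(|j|+3)\lel(m!)^2\lel(m/e)^{2m}$.
The Lagrange polynomials have denominators $(m+j)!\,(m-j)!\geq(m!)^2$, so
they are $\lel1$ at $t$.
On the circle of radius $2m$, the node polynomial has modulus at least
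$(3m^2)^m$.
By Hermite's formula, a holomorphic function bounded by $Ce^{2m}$ in this
disc is interpolated at $t$ with an error $\lel3^{-m}$.

The function $g$ extends holomorphically to $|\im x|<|\re x|/2$.
Due to $|\im\sqrt{x\cdot x}|\leq|\im x|$, it satisfies
$|g(x)|\lesssim e^{|\im x|}/|\re x|$.
If $|z_i-z_j|>20m$, we can therefore interpolate $g(x-y)$ in one variable
after the other, and the error is $\lel3^{-m}$ on the polydisc of radius $3$
around $(z_i,z_j)$.
By Cauchy's estimates, the same holds for its derivatives up to order four
near the supports.
Hence the corresponding entry of $A_0$ is negligible.
The same argument applies to the other two differences.

In each row and column, $\lel Q$ entries remain.
They are $\lel Q^C$, since $\G$ is locally bounded from $L^2$ to $H^2$.
\end{proof}

Let $Z_m$ denote the set of lattice points in $Z+[-m,m]^3$.

\begin{lemma}[Sampling]
\label{le:sampling}
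Let $s_z\in H^{-2}(\bbbr^3)$ be supported in $\Ball(z,2)$ for $z\in Z$,
let $f\in\bbbc^{\hZ}$, and let $v=\G(\sum_zs_z+Jf)$.
Then
\begin{equation*}
  \sum_{z\in Z}\|v\|_{L^2(\Ball(z,2))}^2
  \lel\|(J^Tv)|_{Z_m}\|^2+\sum_{z\in Z}\|s_z\|_{H^{-2}}^2+\|f\|^2.
\end{equation*}
\end{lemma}
\begin{proof}
Write $s_z=x_z\varphi_z$ with $\|\varphi_z\|_{H^{-2}}=1$.
Choose unit vectors $\psi_z\in L^2(\Ball(z,2))$ with
$\psi_z(v)=\|v\|_{L^2(\Ball(z,2))}$.
Lemma~\ref{le:lattice} applies to $\Psi^T\G\Phi$ with $Q\lesssim1$.
It shows that both $\Psi^Tv$ and $X^TJ^Tv$ differ from $X^TH(Yx+f)$ by
$\lel\|x\|+\|f\|$.
\end{proof}

% ============================================================
\section{Absorbing layer}
\label{se:layer}

Let $0<\omega\leq m^{-C_1}$ with a sufficiently large constant $C_1$, and
define the weight
\begin{equation*}
  \bar w(x):=\omega\sum_{z\in Z}\prod_{\nu=1}^3
     \operatorname{sech}\Big(\frac{x_\nu-z_\nu}{200m}\Big).
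\end{equation*}
We have $\bar w\lel\omega$, hence $\bar w\leq1$, and $\bar w\geq\omega/2$ on
$Z_m$.
The norm of $\bar w$ is at most $\kappa^C$ in $\ell^2(\bbbz^3)$ and
negligible in $\ell^2(\bbbz^3\setminus\hZ)$.
Terms with $|x-z|>m^2$ are negligible, so each value costs $\lel1$
operations.

Let $w$ be the restriction of $\bar w$ to $\hZ$.
We identify weights with diagonal matrices.
The aim of this section is to apply
\begin{equation*}
  R:=(I+K)^{-1},\qquad K:=-i\,wHw\in\bbbc^{\hZ\times\hZ}.
\end{equation*}
This matrix describes multiple scattering by small absorbers of strength
$w(z)^2$ placed at the lattice points.

We first split the directions.
Let $T_\nu$ be the unit shift in the $\nu$-th coordinate.
The operators $\Theta_\nu:=(T_\nu-T_\nu^{-1})/(2i)$ on $\ell^2(\bbbz^3)$ are
self-adjoint, commute, and have the Fourier symbols $\sin\xi_\nu$.
For an interval $I$ and $t\in[-1,1]$, let $p_I(t)$ be the probability that
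the average of $m$ independent signs with mean $t$ lies in $I$.
This is a polynomial of degree at most $m$, and Hoeffding's inequality gives
\begin{equation}\label{eq:hoeffding}
  0\leq p_I(t)\leq1,\qquad
  |p_I(t)-1_I(t)|\leq2\exp\big(-m\dist(t,\partial I)^2/2\big).
\end{equation}
Let $I_{-1}:=(-\infty,-0.4)$, $I_0:=[-0.4,0.4]$, $I_1:=(0.4,\infty)$ and
$a:=0.03$, and write $I^s$ for the $s$-neighbourhood of $I$.
For each $c\in\{-1,0,1\}^3$, we define
\begin{equation*}
  P_c:=\prod_{\nu=1}^3p_{I_{c_\nu}}(\Theta_\nu),\qquad
  F_c:=\prod_{\nu=1}^3p_{I_{c_\nu}^{3a}}(\Theta_\nu).
\end{equation*}
These are convolutions with kernels supported in $[-m,m]^3$ and symbols in
$[0,1]$, and the $P_c$ sum to the identity.
On $\ell^2(\bbbz^3)$, we set
\begin{equation*}
  \bar K:=-i\,\bar wH\bar w,\quad \bar K_c:=-i\,\bar wHF_c\bar w,\quad
  \bar R:=(I+\bar K)^{-1},\quad \bar R_c:=(I+\bar K_c)^{-1}.
\end{equation*}
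The first two operators are bounded, because $H$ maps $\ell^1$ to
$\ell^\infty$.
For $v\in\ell^1$, (\ref{eq:kernel}) yields
\begin{equation*}
  \re\langle-iHF_cv,v\rangle
  =\frac{1}{16\pi^2}\int_{S^2}F_c(\xi)\,|\hat v(\xi)|^2\,d\xi\geq0,
\end{equation*}
and the same holds without $F_c$.
Hence $\bar K$, $\bar K_c$ and their restrictions $K$, $K_c$ to $\hZ$ are
\emph{accretive}, i.e., their Hermitian parts are positive semidefinite.
In particular, $\bar R$, $\bar R_c$, $R$ and $R_c:=(I+K_c)^{-1}$ exist and
have norm at most one.

The next lemma is the reason why directions decouple.
It does not use the shape of $Z$.

\begin{lemma}[Conjugation]
\label{le:conjugation}
For $E=\exp(\pm m\Theta_\nu)$ and all $c$, we have
$\|E\bar w\bar R_cE^{-1}\|\leq3$.
\end{lemma}
\begin{proof}
Let $L:=200m$.
We have $|\operatorname{sech}(t+\zeta)|\leq6\operatorname{sech}t$ for real
$t$ and complex $|\zeta|\leq1$.
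Cauchy's estimate gives $|\partial_\nu^j\bar w|\leq6\,j!\,L^{-j}\bar w$.
Moreover, a unit shift changes $\bar w$ at most by the factor $e^{1/L}$.

The commutator of $T_\nu^{\pm1}$ with a diagonal matrix is a difference of
its entries times $T_\nu^{\pm1}$.
The $j$-fold commutator $\operatorname{ad}_{\Theta_\nu}^j(\bar w)$ is
therefore $(2i)^{-j}$ times a sum of $2^j$ terms $d\,T_\nu^l$, where
$|l|\leq j$ and $d$ is a $j$-th difference of $\bar w$, so that
$|d|\leq6\,j!\,L^{-j}e^{j/L}\bar w$.
If we factor out $\bar w$ on either side, the remaining operator has norm at
most $6\,j!\,(2/L)^j$.
Summing the series
$E\bar wE^{-1}=\sum_j(\pm m)^j\operatorname{ad}_{\Theta_\nu}^j(\bar w)/j!$,
we find
\begin{equation*}
  E\bar wE^{-1}=(I+N_1)\bar w=\bar w(I+N_2),\qquad
  \|N_1\|,\|N_2\|\leq6\sum_{j\geq1}100^{-j}<\frac1{10}.
\end{equation*}
The first identity also holds on $\ell^\infty$.
Since $E$ is a convolution with a summable kernel, it commutes with $HF_c$,
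and we obtain
\begin{equation*}
  E(I+\bar K_c)E^{-1}
  =(I+N_1)\big[(I+N_1)^{-1}(I+N_2)^{-1}+\bar K_c\big](I+N_2).
\end{equation*}
The first term in the bracket is within $(10/9)^2-1<1/4$ of the identity,
and the second is accretive.
Hence $\|E\bar R_cE^{-1}\|\leq\frac43(10/9)^2<2$, and
$\|E\bar wE^{-1}\|\leq1.1$ completes the proof.
\end{proof}

\begin{lemma}[Directional splitting]
\label{le:splitting}
The matrix $R-\sum_cR_c\,P_c|_{\hZ\times\hZ}$ is negligible.
\end{lemma}
\begin{proof}
For every $t\in\bbbr$, Lemma~\ref{le:conjugation} implies
\begin{equation*}
  \|1_{[t+a,\infty)}(\pm\Theta_\nu)\,\bar w\bar R_c\,
    1_{(-\infty,t]}(\pm\Theta_\nu)\|\leq3e^{-am}.
\end{equation*}
Let $\Pi^s$ be the spectral projection of $(\Theta_1,\Theta_2,\Theta_3)$ for
the box $\prod_\nu I_{c_\nu}^s$.
The complement of a box is a union of at most six half-spaces, so
$(I-\Pi^{2a})\bar w\bar R_c\Pi^a$ is negligible.
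By (\ref{eq:hoeffding}), $(I-\Pi^a)P_c$ and $(I-F_c)\Pi^{2a}$ are
negligible, too.
We conclude that
\begin{equation*}
  O_c:=(I-F_c)\bar w\bar R_cP_c
\end{equation*}
is negligible on $\ell^2$.
It is even negligible from $\ell^2$ to $\ell^1$.
On $\hZ+[-m,m]^3$, this follows from the Cauchy-Schwarz inequality, and
elsewhere only the values of $\bar w$ outside $\hZ$ contribute.

The resolvent identity gives
$(\bar R-\bar R_c)P_c=i\bar R\,\bar wH\,O_c$, and $\bar wH$ maps $\ell^1$ to
$\ell^2$ with norm at most $\kappa^C$.
Thus $\bar R-\sum_c\bar R_cP_c$ is negligible.
Setting $\bar w$ to zero outside $\hZ$ changes $\bar K$ and $\bar K_c$
negligibly and preserves accretivity, so it also changes the inverses
negligibly.
\end{proof}

We next show that $K_c$ is almost triangular.
Let $c\neq0$ and fix $\nu$ with $c_\nu\neq0$.
After a reflection, we may assume $c_\nu=1$.
For $z,z'\in\hZ$ with $z_\nu>z'_\nu$, let $\ell\geq1$ be the largest power
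of two such that $z_\nu$ and $z'_\nu$ lie in different dyadic intervals of
length $\ell$.
We \emph{keep} the pair $(z,z')$ if the dyadic cubes of side $\ell$
containing $z$ and $z'$ have distance at most $8\ell$.
Let $L_c$ consist of the entries of $K_c$ for the kept pairs, and let
$L_0:=0$.

\begin{lemma}[Triangular part]
\label{le:triangular}
We have $\|K_c-L_c\|\leq1/4$ for all $c$.
\end{lemma}
\begin{proof}
Let $|z|\geq4m$, $\hat z:=z/|z|$ and $y\in[-m,m]^3$.
Taylor expansion gives
$g(z-y)=g(z)e^{-iy\cdot\hat z}+\mathcal{O}(m^2|z|^{-2})$.
Summing against the kernel of $F_c$ yields
\begin{equation*}
  |(HF_c)(z)-g(z)F_c(\hat z)|\lel|z|^{-2}.
\end{equation*}
If $c\neq0$ and a pair $(z,z')$ is not kept, then either $z_\nu\leq z'_\nu$
or $z_\nu-z'_\nu<2\ell<|z-z'|/4$.
The direction $\xi$ of $z-z'$ then satisfies $\sin\xi_\nu\leq1/4$.
Since $I_1^{3a}$ begins at $0.31$, the value $F_c(\xi)$ is negligible.
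If $c=0$, it is negligible for all $\xi\in S^2$, because some
$|\sin\xi_\nu|$ is at least $\sin(1/\sqrt3)>0.54$, while $I_0^{3a}$ ends at
$0.49$.

Up to negligible terms, the entries of $K_c-L_c$ are therefore
$\lel\omega^2(1+|z-z'|)^{-2}$.
By (\ref{eq:cover}), each of the $\lesssim m$ dyadic shells contributes
$\lel\omega^2$ to a row or column sum.
Schur's test gives $\|K_c-L_c\|\lel\omega^2$ up to a negligible term, and we
choose $C_1$ accordingly.
\end{proof}

\begin{theorem}[Directional sweeping]
\label{th:sweeping}
Let (\ref{eq:cover}) hold.
There is a matrix $\widetilde R$ with $\widetilde R-R$ negligible such that
$\widetilde R$ and $\widetilde R^*$ can be applied in $\lel\kappa^2$
operations, including the setup.
\end{theorem}
\begin{proof}
The matrix $L_c$ consists of blocks belonging to pairs of dyadic cubes, and
there are $\lel(\kappa/\ell)^2$ blocks of side $\ell$.
To apply one of them, we multiply by $w$, convolve with $F_c$, use
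Lemma~\ref{le:summation} on a set of diameter $\lesssim\ell+m$, and multiply
by $w$ again.
This takes $\lel\ell^2$ operations, so all blocks together take
$\lel\kappa^2$.
The resulting approximation $\widetilde L_c$ has the same block pattern as
$L_c$.

We solve $(I+\widetilde L_c)y=f$ by recursion over the dyadic intervals for
$z_\nu$.
We solve in the left half of the interval, subtract the contribution of the
blocks leading from the left half to the right half, and then solve in the
right half.
On intervals of length one, the matrix is the identity.
This \emph{sweep} uses each block once.

Let $\widetilde K_c$ be the approximation of $K_c$ provided by
Lemma~\ref{le:summation}.
Accretivity and Lemma~\ref{le:triangular} give $\|(I+L_c)^{-1}\|\leq4/3$, so
the iteration
\begin{equation*}
  y\gets(I+\widetilde L_c)^{-1}\big(f-(\widetilde K_c-\widetilde L_c)y\big)
\end{equation*}
contracts by a factor of at most $1/2$.
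Starting from zero, $m$ steps apply $R_c$ up to a negligible error.
Lemma~\ref{le:splitting} now defines $\widetilde R$.
All steps are linear, and running their adjoints in reverse order applies
$\widetilde R^*$.
\end{proof}

% ============================================================
\section{Lipschitz obstacles}
\label{se:lipschitz}

Let $\Omega_-:=\kappa\Omega$ be the scaled obstacle, $\Omega_+$ its exterior
and $\Gamma$ its boundary.
We set
\begin{equation*}
  U_t:=\{x\in\bbbr^3 : \dist(x,\Gamma)\leq t\},\qquad
  Z:=\bbbz^3\cap U_6,\qquad U:=U_{m^2+7}.
\end{equation*}
Then (\ref{eq:cover}) holds, and $U$ contains the supports of $\beta_z$ for
$z\in\hZ$.
Let $u^{\mathrm{in}}$ be the scaled plane wave and $u$ the scaled total
field, extended by zero.
The work will depend on the \emph{layer intensity}
\begin{equation*}
  \tau(k):=\kappa^{-2}\|u\|_{L^2(U)}^2.
\end{equation*}

Trace and regularity estimates on $\Gamma$ are uniform in $\kappa$, since
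they can be localized to patches of unit size.
We use the following consequence of Caccioppoli's inequality and Ne\v{c}as'
theorem \cite[Theorem~4.24]{MC00}:
if $v$ is locally in $H^1$ on one side of $\Gamma$, solves $-\Delta v-v=F$
there, and satisfies $v=0$ or $\partial_nv=0$ on $\Gamma$, then
\begin{equation}\label{eq:necas}
  \|v\|_{H^1(\Gamma)}+\|\partial_nv\|_{L^2(\Gamma)}
  \lesssim\|v\|_{L^2(U_3)}+\|F\|_{L^2(U_3)},
\end{equation}
with the volume norms taken on that side.
To treat both boundary conditions at once, we let
\begin{align*}
  \gamma v&:=v|_\Gamma, & \mathcal{X}&:=L^2(\Gamma), &
  \mathcal{W}&:=H^{-1/2}(\Gamma) & &\text{(sound-soft)},\\
  \gamma v&:=\partial_nv, & \mathcal{X}&:=H^1(\Gamma), &
  \mathcal{W}&:=H^{1/2}(\Gamma) & &\text{(sound-hard)}.
\end{align*}
A density $\mu\in\mathcal{W}$ defines the source
$\gamma^T\mu:v\mapsto\int_\Gamma\mu\,\gamma v$.
Its field $\G\gamma^T\mu$ is the single or double layer potential.
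This field is locally in $H^1$ on both sides of $\Gamma$, and its image
under $\gamma$ lies in $\mathcal{W}'$ and is the same from both sides
\cite[Chapter~6]{MC00}.
Green's representation formula and (\ref{eq:necas}) give
\begin{equation}\label{eq:density}
  u=u^{\mathrm{in}}+\G\gamma^T\mu,\qquad
  \|\mu\|_{\mathcal{X}}\lesssim\|u\|_{L^2(U)}.
\end{equation}
By (\ref{eq:kernel}), the far-field pattern of any field
$v=\G(\gamma^T\mu'+f)$ with $\mu'\in\mathcal{W}$ and $f\in L^2(U)$ satisfies
\begin{equation}\label{eq:flux}
  \|v^\infty\|_{L^2(S^2)}^2
  =\im\langle\gamma v,\mu'\rangle+\im\langle v,f\rangle.
\end{equation}

We discretize with the scaled mesh width $\theta:=\omega^4$.
Let $(\lambda_i)_{i\in\Idx}$ be a non-negative partition of unity on $\Gamma$
whose supports have diameter at most $\theta$ and bounded overlap, with
Lipschitz constants $\lesssim1/\theta$ and $\int\lambda_i\gtrsim\theta^2$.
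Hat functions on a quasi-uniform mesh are an example.
We let
\begin{equation*}
  \mu_x:=\theta^{-1}\sum_ix_i\lambda_i,\qquad
  \varphi_i=\psi_i:=\theta^{-1}\gamma^T\lambda_i,\qquad
  \langle Dx,x\rangle:=\|x\|^2+\|\mu_x\|_{\mathcal{X}}^2.
\end{equation*}
The matrix $D$ is sparse with $\|D\|\lesssim\theta^{-2}$.
The Galerkin matrix $A:=\Phi^T\G\Phi$ satisfies Definition~\ref{de:matrix}
with $Q\sim\theta^{-2}$, provided that this number is at most $\kappa$, and
we have $X=Y$.

The operator $\mu\mapsto\sum_i\lambda_i\int\mu\lambda_i/\int\lambda_i$ is
self-adjoint, bounded on $L^2(\Gamma)$ and on $H^1(\Gamma)$, and its error
from $H^1(\Gamma)$ to $L^2(\Gamma)$ is $\lesssim\theta$.
By interpolation and duality, it provides a vector $x_*$ with
\begin{equation}\label{eq:approximation}
  \langle Dx_*,x_*\rangle\lesssim\|\mu\|_{\mathcal{X}}^2,\qquad
  \|\mu-\mu_{x_*}\|_{\mathcal{W}}\lesssim\theta^{1/2}\|\mu\|_{\mathcal{X}}.
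\end{equation}

Our method adds the absorbing layer and a small loss on the surface.
We look for $x\in\bbbc^\Idx$ and $r\in\bbbc^{\hZ}$ such that
\begin{equation}\label{eq:damped}
  u_h:=u^{\mathrm{in}}+\G(\Phi x+Jwr)
  \quad\text{satisfies}\quad
  \Phi^Tu_h=-i\omega^2Dx,\quad wJ^Tu_h=-ir.
\end{equation}

\begin{lemma}[Damped system]
\label{le:damped}
The system (\ref{eq:damped}) has a unique solution.
If $Q\leq\kappa$, it can be computed up to a negligible error in
$\lel\omega^{-C}\kappa^2$ operations.
\end{lemma}
\begin{proof}
Let $W:=wJ^T\G\Phi$.
The second equation means $r=iR(Wx+wJ^Tu^{\mathrm{in}})$, and the first
becomes
\begin{equation*}
  Sx=-\Phi^Tu^{\mathrm{in}}-iW^TRwJ^Tu^{\mathrm{in}},\qquad
  S:=A+i\omega^2D+iW^TRW.
\end{equation*}
For arbitrary $x$, let $r:=iRWx$ and $v:=\G(\Phi x+Jwr)$.
Then $wJ^Tv=-ir$ and $Sx=\Phi^Tv+i\omega^2Dx$, so (\ref{eq:flux}) gives
\begin{equation*}
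  \im\langle Sx,x\rangle=\|v^\infty\|^2+\|r\|^2+\omega^2\langle Dx,x\rangle.
\end{equation*}
Hence $\|S^{-1}\|\leq\omega^{-2}$.

Now let $Q\leq\kappa$ and $V:=w^{-1}Y$.
Due to $w\geq\omega/2$ on $Z_m$, Lemma~\ref{le:lattice} yields
$A=A_0+iV^TKV$ and $W=iKV+N$, where $A_0$, $V$ and $N$ have norms
$\lel\omega^{-C}$.
We have $K^T=K$ and $KR=RK=K-KRK=I-R$, so the large terms cancel:
\begin{equation*}
  S=A_0+i\omega^2D+iV^T(I-R)V-V^T(I-R)N-N^T(I-R)V+iN^TRN.
\end{equation*}
Thus the condition number of $S$ is $\lel\omega^{-C}$.
Lemmas~\ref{le:summation} and \ref{le:lattice} and Theorem~\ref{th:sweeping}
apply negligible perturbations of $S$, $W$, $R$ and their adjoints in
$\lel\omega^{-C}\kappa^2$ operations.
The conjugate gradient method for the perturbed normal equations reaches a
negligible error in $\lel\omega^{-C}$ steps.
\end{proof}

\begin{lemma}[Far-field error]
\label{le:farfield}
If $\tau\geq\max\{1,\tau(k)\}$, we have
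$\|(u_h-u)^\infty\|_{L^2(S^2)}\lel\omega\tau^{1/2}\kappa$.
\end{lemma}
\begin{proof}
Let $\alpha:=\tau^{1/2}\kappa$, so that $\|u\|_{L^2(U)}\leq\alpha$ and
$\|wJ^Tu\|\lel\omega\alpha$.
We apply (\ref{eq:flux}) to $e:=u_h-u=\G(\gamma^T(\mu_x-\mu)+Jwr)$.
Using $\gamma u=0$ and (\ref{eq:damped}), we obtain
\begin{equation*}
  \|e^\infty\|^2=-\omega^2\re\langle Dx,x-x_*\rangle
   +\im\langle\gamma u_h,\mu_{x_*}-\mu\rangle
   -\|r\|^2-\im\langle wJ^Tu,r\rangle.
\end{equation*}
With $E^2:=\|e^\infty\|^2+\omega^2\langle Dx,x\rangle+\|r\|^2$, the bounds
(\ref{eq:density}) and (\ref{eq:approximation}) and $\theta^{1/2}=\omega^2$
lead to
\begin{equation}\label{eq:energy}
  E^2\lel\omega\alpha E+\omega^2\alpha\|\gamma u_h\|_{\mathcal{W}'}.
\end{equation}
On both sides of $\Gamma$, we have $-\Delta u_h-u_h=Jwr$.
We test with $\eta^2\bar u_h$, where $\eta$ equals one on $U_1$ and vanishes
outside $U_2$.
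By the jump relations, the boundary terms add up to
$\langle\gamma u_h,\mu_x\rangle=-i\omega^2\langle Dx,x\rangle$, up to sign
and conjugation.
They disappear when we take the real part.
Together with the trace theorem, this gives
\begin{equation*}
  \|\gamma u_h\|_{\mathcal{W}'}
  \lesssim\|u_h\|_{H^1(U_1\setminus\Gamma)}+\|r\|
  \lesssim\|u_h\|_{L^2(U_2)}+\|r\|.
\end{equation*}
We apply Lemma~\ref{le:sampling} to $u_h-u^{\mathrm{in}}$ with
$s_z:=\sum_{z_i=z}x_i\varphi_i$.
Here $\sum_z\|s_z\|_{H^{-2}}^2\lesssim\|x\|^2$ holds independently of
$\theta$, and (\ref{eq:damped}) gives
$\|(J^Tu_h)|_{Z_m}\|\leq2\|r\|/\omega$.
The plane wave contributes $\lel\kappa$, so
\begin{equation*}
  \|u_h\|_{L^2(U_2)}\lel\kappa+\|r\|/\omega+\|x\|\lel\alpha+E/\omega.
\end{equation*}
Now (\ref{eq:energy}) reads $E^2\lel\omega\alpha E+\omega^2\alpha^2$, which
implies $E\lel\omega\alpha$.
\end{proof}

No resolvent estimate has been used so far.
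Trapping enters only through $\tau(k)$, and this quantity is small on
average for every obstacle.

\begin{lemma}[Mean intensity]
\label{le:intensity}
For fixed $C_0$ and large $\kappa_1$, the mean of $\tau(k)$ over the shell
$\kappa_1\leq|k|\leq2\kappa_1$ is $\mathcal{O}(\log^2\kappa_1)$.
\end{lemma}
\begin{proof}
We work in the original coordinates and denote by $\Delta_+$ the exterior
Laplacian with the given boundary condition.
We need one half of the eigenfunction expansion (cf.\ \cite{WI75}).
Let $f\in L^2$ have compact support, and let $v$ be the outgoing solution of
$(-\Delta_+-\kappa^2)v=f$.
Green's formula gives $v^\infty(\xi)=(4\pi)^{-1}\int u_{-\kappa\xi}f$ and
$\im\langle v,f\rangle=\kappa\|v^\infty\|^2$.
By limiting absorption and Stone's formula, $\pi^{-1}\im\langle v,f\rangle$
is the density at $\kappa^2$ of the absolutely continuous spectral measure
of $f$.
For $0<t\leq1$, we obtain
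\begin{equation*}
  \frac{1}{(2\pi)^3}\int_{\bbbr^3}e^{-t|k|^2}\Big|\int u_kf\Big|^2\,dk
  \leq\langle e^{t\Delta_+}f,f\rangle\lesssim t^{-3/2}\|f\|_{L^1}^2.
\end{equation*}
The last step is the heat kernel bound.
It follows from comparison with free space in the Dirichlet case, and from
the extension property of Lipschitz domains in the Neumann case
\cite[Chapter~2]{DA89}.

We take $t=\kappa_1^{-2}$ and let $f$ approach a point mass.
By Fatou's lemma, the mean of $|u_k(x)|^2$ over the shell is $\lesssim1$ for
every exterior point $x$.
Finally, $\tau(k)$ is at most $2\kappa_1$ times the integral of $|u_k|^2$
over a fixed neighbourhood of $\partial\Omega$ of volume
$\mathcal{O}(\kappa_1^{-1}\log^2\kappa_1)$.
\end{proof}

\begin{theorem}[Complexity for Lipschitz obstacles]
\label{th:lipschitz}
Let $\Omega$ be a sound-soft or sound-hard Lipschitz obstacle.
There are $C$ and $\kappa_0$ with the following properties.
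\begin{enumerate}
\item Given $k$ with $\kappa=|k|\geq\kappa_0$, $\epsilon\in(0,1)$ and
  $\tau\geq\max\{1,\tau(k)\}$, we can compute in
  \begin{equation*}
    \kappa^2(\tau\log\kappa/\epsilon)^C\text{ operations}
  \end{equation*}
  the coefficients of a discrete source whose far-field pattern differs from
  $u_k^\infty$ by at most $\epsilon$ in $L^2(S^2)$.
\item For $\delta\in(0,1)$ and $\kappa_1\geq\kappa_0$, we have
  $\tau(k)\leq C\delta^{-1}\log^2|k|$ on the shell
  $\kappa_1\leq|k|\leq2\kappa_1$, except on a fraction of at most $\delta$
  of its volume.
\end{enumerate}
In particular, the algorithm with $\tau=\log^3\kappa$ takes
$\kappa^2(\log\kappa/\epsilon)^C$ operations and reaches the accuracy
$\epsilon$ for all $k$ outside a set of density zero in $\bbbr^3$ that does
not depend on $\epsilon$.
\end{theorem}
\begin{proof}
Returning to the original coordinates divides far-field patterns by $\kappa$.
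By Lemma~\ref{le:farfield}, the choice $\omega=\epsilon\tau^{-1/2}m^{-C}$
therefore gives an error of at most $\epsilon/2$.
If $Q\leq\kappa$, we have $\epsilon\geq1/\kappa$ and use
Lemma~\ref{le:damped}.
Otherwise $\kappa\lesssim\omega^{-8}$, and Gaussian elimination applied to
(\ref{eq:damped}) stays within the bound.
The second claim follows from Lemma~\ref{le:intensity} and Markov's
inequality.
\end{proof}

% ============================================================
\section{Preconditioning}
\label{se:precond}

In the previous section, the absorption was accepted as part of the error.
We can also compensate for it exactly.
Let $A$ be any boundary element matrix, and let $U$ be a bounded measurable
set containing the supports of $\beta_z$ for $z\in\hZ$.

\begin{definition}[Layer stability]
\label{de:stability}
Let $\Lambda\geq1$.
We call $A$ \emph{$\Lambda$-stable} if
\begin{equation*}
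  \|x\|+\|\G(\Phi x+f)\|_{L^2(U)}
  \leq\Lambda\big(\|Ax+\Psi^T\G f\|+\|f\|_{L^2(U)}\big)
\end{equation*}
holds for all $x\in\bbbc^\Idx$ and $f\in L^2(U)$.
\end{definition}

Thus $\Lambda$ bounds the discrete solution operator when sources and
observations are close to the surface.

\begin{theorem}[Preconditioner]
\label{th:precond}
Let (\ref{eq:cover}) hold, and let $A$ be $\Lambda$-stable with
$\Lambda\leq\kappa$.
For every $b$, the system $Ax=b$ can be solved with a negligible relative
error in $\lel Q^C\Lambda\kappa^2$ operations.
\end{theorem}
\begin{proof}
Take $\omega=m^{-C_1}$, $V_X:=w^{-1}X$ and $V_Y:=w^{-1}Y$, so that
$A=A_0+iV_X^TKV_Y$.
The extended matrix
\begin{equation*}
  M:=\begin{pmatrix}A_0&iV_X^T(I-R)\\ V_Y&-R\end{pmatrix}
\end{equation*}
has norm $\lel Q^C$.
Suppose that $M(x,y)=(b,r)$, and let $q:=Ry=V_Yx-r$.
Since $(I-R)y=Kq$, the first row becomes
\begin{equation*}
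  Ax-X^THwr=b.
\end{equation*}
For $r=0$, the vector $x$ therefore solves our system.

For general $r$, let $f:=-Jwr$ and $v:=\G(\Phi x+f)$.
Lemma~\ref{le:lattice} gives $\|Ax+\Psi^T\G f\|\lel Q^C(\|b\|+\|r\|)$, and
stability yields
\begin{equation*}
  \|x\|+\|v\|_{L^2(U)}\lel Q^C\Lambda(\|b\|+\|r\|).
\end{equation*}
By Lemma~\ref{le:lattice} again, $iKq=wH(Yx-wr)$ differs from $wJ^Tv$ by
$\lel Q^C\|x\|$.
Hence $y=q+Kq$ satisfies a bound of the same form, and
$\|M^{-1}\|\lel Q^C\Lambda$.

Theorem~\ref{th:sweeping} and Lemma~\ref{le:lattice} apply a negligible
perturbation of $M$ and its adjoint in $\lel Q^C\kappa^2$ operations.
The conjugate gradient method for its normal equations needs
$\lel Q^C\Lambda$ steps.
\end{proof}

% ============================================================
\section{Piecewise smooth obstacles}
\label{se:piecewise}

We return to the sets $\Omega_\pm$, $\Gamma$, $Z$ and $U$ of
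Section~\ref{se:lipschitz} and consider the sound-soft problem.
A \emph{curved simplex} is the image of a closed simplex under a $C^\infty$
embedding of a neighbourhood of it.
We assume that the Lipschitz surface $\partial\Omega$ is a finite union of
curved triangles.
This includes Lipschitz polyhedra, cylinders and smooth obstacles.

Fix $R_0$ with $\Omega\subseteq\Ball(0,R_0)$.
Let $\rho\geq1$ be such that, in the original coordinates, the outgoing
exterior Dirichlet resolvent has norm at most $\rho/\kappa$ on
$L^2(\Ball(0,3R_0)\setminus\Omega)$.
We can take $\rho\lesssim1$ for star-shaped Lipschitz obstacles and for
smooth nontrapping obstacles, and $\rho\lesssim\log\kappa$ for two disjoint
smooth convex obstacles with positive curvature; see
\cite[Section~1]{CHSPGISM20} and the references there.

We have to show that solutions do not concentrate near $\Gamma$.
Let $B:=\Ball(0,2R_0\kappa)$.
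Let $v$ be locally in $H^1$ on $\Omega_+$ or on $\Omega_-$, with $v=0$ on
$\Gamma$ and $-\Delta v-v=F\in L^2$.
We extend $v$ and $F$ by zero, let $n$ be the outer normal of that domain,
and set
\begin{equation*}
  \En(v):=\kappa^{-1}\|v\|_{H^1(B)}^2+\int_B|F|\,(|\nabla v|+|v|).
\end{equation*}
For a smooth real vector field $\zeta$ supported in $B$, the
Rellich-Morawetz identity reads
\begin{align}
  q_\zeta(v)&:=\int2\re\langle(D\zeta)\nabla v,\nabla v\rangle
     -\tfrac12(\Delta\dv\zeta)|v|^2\notag\\
  &\phantom{:}=\int_\Gamma(\zeta\cdot n)|\partial_nv|^2
     +\re\int F\,\big(2\zeta\cdot\nabla\bar v+(\dv\zeta)\bar v\big).
  \label{eq:morawetz}
\end{align}
It is valid on Lipschitz domains (cf.\ \cite{CHSPGISM20}).
There is a smooth field $\zeta_0$ that is uniformly transversal to
$\partial\Omega$ \cite[Lemma~1.5.1.9]{GR85}, and $\zeta=\zeta_0(\cdot/\kappa)$
gives
\begin{equation}\label{eq:normal}
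  \|\partial_nv\|_{L^2(\Gamma)}^2\lesssim\En(v).
\end{equation}
A single further multiplier handles vertices, edges and faces.
We write $[y]:=(1+|y|^2)^{1/2}$.

\begin{lemma}[Multiplier]
\label{le:multiplier}
Let $d\in\{1,2,3\}$, $\zeta(y):=\operatorname{arsinh}(|y|)\,y/|y|$ and
$v\in C_c^\infty(\bbbr^d)$.
Assume $v(0)=0$ if $d=1$, and assume that $v$ has a zero on every circle
around the origin if $d=2$.
Then
\begin{equation*}
  q_\zeta(v)\geq\frac14\int_{\bbbr^d}
     \frac{|\nabla v|^2}{[y]}+\frac{|v|^2}{[y]^3}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $r:=|y|$, $s:=[y]$ and $h:=\operatorname{arsinh}r$.
The radial eigenvalue of $D\zeta$ is $1/s$, and the others equal
$h/r\geq1/s$.

For $d=3$, we have $\Delta\dv\zeta=-(2r^2+5)s^{-5}\leq-2s^{-3}$, which
suffices.

For $d=2$, we have $\Delta\dv\zeta=h/r^3-1/(sr^2)-3s^{-5}$.
In polar coordinates, the integrand of $q_\zeta$ is
\begin{equation*}
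  \frac2s|\partial_rv|^2
  +\frac{2h}{r^3}\Big(|\partial_\vartheta v|^2-\frac{|v|^2}{4}\Big)
  +\Big(\frac{1}{2sr^2}+\frac{3}{2s^5}\Big)|v|^2.
\end{equation*}
The middle term has a non-negative integral over each circle by Wirtinger's
inequality.
Dropping it leaves at least $|v|^2/(2s^3)$.
Replacing $h/r$ by $1/s$ in it leaves at least $2|\nabla v|^2/s$.
We average these two bounds.

For $d=1$, we have $\Delta\dv\zeta=(2r^2-1)s^{-5}\leq2s^{-3}$.
The claim follows from the Hardy inequality
$\int|v'|^2/s-|v|^2/s^3=\int y^2|(v/y)'|^2/s\geq0$.
\end{proof}

\begin{lemma}[Non-concentration]
\label{le:concentration}
We have $\|v\|_{H^1(U)}^2\lel\En(v)$.
\end{lemma}
\begin{proof}
Let $\sigma$ be one of the scaled triangles, or one of their edges or
vertices.
Let $d_\sigma$ be the distance to $\sigma$, and let $\nabla^\sigma v$ be the
component of $\nabla v$ normal to $\sigma$ at a nearest point.
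We regard the empty simplex as the only facet of a vertex, with
$d_\emptyset:=\kappa$ and $\nabla^\emptyset:=\nabla$.
We prove
\begin{equation*}
  I_\sigma:=\int_B\frac{|\nabla^\sigma v|^2}{[d_\sigma]}
     +\frac{|v|^2}{[d_\sigma]^3}\lel\En(v)
\end{equation*}
by induction on the dimension.
The case $\sigma=\emptyset$ is obvious.

For $\sigma\neq\emptyset$, we use tubular coordinates $(p,y)$, where $p$
lies on an extension of $\sigma$ and $y$, with $|y|\leq\kappa/C$, refers to a
smooth orthonormal frame of the normal space.
Let $b_j(p)$ be $\kappa$ times the barycentric coordinates of $p$, and let
$\sigma_j$ be the facet $b_j=0$.
Take a smooth $\chi$ that vanishes below $1$ and equals one above $2$, and
let
\begin{equation*}
  \eta:=\prod_j\chi\Big(\frac{b_j(p)}{C_2[y]}\Big).
\end{equation*}
If $C_2$ is large, the support of $\eta$ lies in the tube and in $B$, and
$|y|=d_\sigma$ holds on it.

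Suppose that $\sigma$ is an edge.
By the implicit function theorem, the normal plane at $p$ cuts the adjacent
triangle in a curve that starts at $p$ and reaches a distance
$\gtrsim\min_jb_j(p)$.
For large $C_2$, every circle around $p$ in this plane on which
$\eta\neq0$ therefore meets $\Gamma$.
If $\sigma$ is a triangle, the point $y=0$ lies on $\Gamma$.
After approximating $v$ by smooth functions that vanish near $\Gamma$, we can
thus apply Lemma~\ref{le:multiplier} to $\eta v$ in every normal space.

Let $\zeta$ be the field of that lemma in the variable $y$, cut off away
from the support of $\eta$.
It satisfies $|\zeta|\lesssim m$, and its derivatives are $\lesssim m/[y]$.
In our coordinates, the Euclidean metric differs from the product metric by
$\mathcal{O}(|y|/\kappa)$ and has derivatives of size
$\mathcal{O}(1/\kappa)$.
Hence $q_\zeta(\eta v)$ differs by $\lesssim m\kappa^{-1}\|v\|_{H^1(B)}^2$
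from the integral over $p$ of the forms on the normal spaces.
Applying (\ref{eq:morawetz}) to $\eta v$ and using (\ref{eq:normal}), we get
\begin{equation}\label{eq:induction}
  \int\frac{|\nabla_y(\eta v)|^2}{[y]}+\frac{|\eta v|^2}{[y]^3}
  \lel\En(v)+\int|2\nabla\eta\cdot\nabla v+v\Delta\eta|
      \Big(|\nabla^\sigma v|+\frac{|v|}{[y]}\Big).
\end{equation}
Let $S_j\subseteq B$ be the set where $[d_{\sigma_j}]\leq C[d_\sigma]$ with a
large $C$.
Tangent spaces vary with Lipschitz constant $\lesssim1/\kappa$, so
\begin{equation}\label{eq:facet}
  |\nabla^\sigma v|\lesssim|\nabla^{\sigma_j}v|
     +\frac{[d_\sigma]}{\kappa}|\nabla v|\qquad\text{on }S_j.
\end{equation}
For $p\in\sigma$, we have $d_{\sigma_j}(p)\lesssim b_j(p)$.
On the support of $\eta$, the $j$-th factor of $\eta$ therefore varies only
in $S_j$.
Its gradient is a combination of $\nabla b_j$ and $\nabla[y]$ with
coefficients $\lesssim1/[y]$, and both vectors are bounded and normal to
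$\sigma_j$ up to $\mathcal{O}([y]/\kappa)$.
Together with $|\Delta\eta|\lesssim[y]^{-2}$ and (\ref{eq:facet}), this
bounds the last integral in (\ref{eq:induction}) by a multiple of
$\En(v)+\sum_jI_{\sigma_j}$.

This controls the part of $I_\sigma$ where $\eta=1$.
At every other point, either $d_\sigma\gtrsim\kappa$, or the nearest point of
$\sigma$ lies on a facet, or $b_j\leq2C_2[y]$ for some $j$.
In each case the point belongs to some $S_j$, and (\ref{eq:facet}) gives the
same bound.
This completes the induction.

Summing over the triangles yields $\|v\|_{L^2(U_{m^2+8})}^2\lel\En(v)$, and
Caccioppoli's inequality adds the gradient on $U$.
\end{proof}

We now choose a discretization with a scaled mesh width $\theta\leq1$.
Let $\Gamma$ be partitioned into elements $\Gamma_i$ with
$\Gamma\cap\Ball(p_i,\theta/C)\subseteq\Gamma_i\subseteq\Ball(p_i,\theta)$
for points $p_i\in\Gamma$.
We use the $L^2(\Gamma)$-normalized piecewise constant densities.
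To remove the interior resonances of the single layer operator, we add the
$L^2$-normalized indicator functions of all cubes of the grid $\theta\bbbz^3$
that are contained in $\Omega_-\cap U_5$.
Let $\Pi$ be the orthogonal projection onto the span of these indicator
functions.
With $\Psi=\Phi$ and $x=(x_\Gamma,x_V)$, we define
\begin{equation}\label{eq:galerkin}
  A:=\Phi^T\G\Phi+i\begin{pmatrix}0&0\\0&I\end{pmatrix}.
\end{equation}
This matrix has $Q\sim\theta^{-3}$ and dimension
$\lesssim\kappa^2\theta^{-3}$.
The cubes absorb only inside the obstacle, so they do not change the exact
exterior problem.

\begin{lemma}[Continuous stability]
\label{le:continuous}
Let $\theta\leq m^{-C}$ with $C$ sufficiently large, and let $F\in L^2(U)$.
The problem $(-\Delta-1-i\Pi)v=F$ in $\Omega_+\cup\Omega_-$ with $v=0$ on
$\Gamma$ has a unique outgoing solution, and
\begin{equation}\label{eq:continuous}
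  \|v\|_{L^2(U)}+\|\partial_nv_+\|_{L^2(\Gamma)}
   +\|\partial_nv_-\|_{L^2(\Gamma)}\lel\rho\|F\|.
\end{equation}
\end{lemma}
\begin{proof}
In $\Omega_+$, we first allow any $F$ supported in
$B':=\Ball(0,3R_0\kappa)$.
The definition of $\rho$ gives $\|v\|_{L^2(B')}\leq\rho\kappa\|F\|$, hence
$\En(v)\lesssim\rho^2\kappa\|F\|^2$.
By Lemma~\ref{le:concentration} and (\ref{eq:normal}),
\begin{equation}\label{eq:exterior}
  \|v\|_{L^2(U)}+\|\partial_nv\|_{L^2(\Gamma)}\lel\rho\kappa^{1/2}\|F\|.
\end{equation}
The resolvent has a symmetric kernel, so transposing gives
$\|v\|_{L^2(B')}\lel\rho\kappa^{1/2}\|F\|$ for $F\in L^2(U)$.
For such $F$, we get $\En(v)\lel\rho^2\|F\|^2+\|F\|\,\|v\|_{H^1(U)}$.
A second use of Lemma~\ref{le:concentration} and (\ref{eq:normal}) proves
the exterior estimate.

In $\Omega_-$, let $\alpha:=\|v\|_{H^1(U)}$ and $F':=F+i\Pi v$.
Testing with $\bar v$ gives
\begin{equation*}
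  \|\Pi v\|^2\leq\|F\|\alpha,\qquad
  \|v\|_{L^2}^2\leq\|\nabla v\|_{L^2}^2+\|F\|\alpha.
\end{equation*}
Poincar\'e's inequality yields
$\|v\|_{L^2(U_3)}\lesssim\|\Pi v\|+\theta\alpha$.
For a grid cube that meets $\Gamma$, we use here that $v$ vanishes on a fixed
fraction of the concentric cube of side $3\theta$.
Now (\ref{eq:necas}) gives
$\|\partial_nv\|\lesssim\|F\|+\|\Pi v\|+\theta\alpha$, and
(\ref{eq:morawetz}) with $\zeta(x)=x/\kappa$ on $\Omega_-$ gives
$\En(v)\lesssim\|\partial_nv\|^2+\|F'\|\alpha$.
By Lemma~\ref{le:concentration},
\begin{equation*}
  \alpha^2\lel\theta^2\alpha^2+\|F\|^2+\|F\|\alpha+\|F\|^{1/2}\alpha^{3/2}.
\end{equation*}
For small $\theta$, this implies $\alpha\lel\|F\|$ and then
$\|\partial_nv\|\lel\|F\|$.
Existence follows from the Fredholm alternative.
\end{proof}

\begin{theorem}[Complexity for piecewise smooth obstacles]
\label{th:piecewise}
Fix $p>0$, and let $C_0$ and $\kappa$ be sufficiently large.
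Let $\theta\leq\rho^{-2}m^{-C}$ with $C$ sufficiently large.
Then the matrix (\ref{eq:galerkin}) is invertible, and for every $b$ the
system $Ax=b$ can be solved with relative error $\kappa^{-p}$ in
\begin{equation*}
  \kappa^2(m/\theta)^C\text{ operations}.
\end{equation*}
For $b=-\Phi^Tu^{\mathrm{in}}$, the field $u_h:=u^{\mathrm{in}}+\G\Phi x$
satisfies, in the original coordinates,
\begin{equation*}
  \|u_h-u_k\|_{L^2(\Ball(0,2R_0)\setminus\Omega)}\lel\rho^2\theta^{1/2}.
\end{equation*}
\end{theorem}
\begin{proof}
We verify Definition~\ref{de:stability}.
Given $x$ and $f$, let $y:=\G(\Phi x+f)$ and $b:=Ax+\Phi^T\G f$, and let
$\mu$ be the density with coefficients $x_\Gamma$.
Then
\begin{equation}\label{eq:discrete}
  (-\Delta-1-i\Pi)y=\gamma^T\mu+f',\qquad f':=f-i\Phi(0,b_V),
\end{equation}
and $b_\Gamma$ contains the coefficients of the projection of $y|_\Gamma$
onto the piecewise constants.
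Let $\alpha:=\|y\|_{H^1(U_1)}$ and $\beta:=\|y\|_{L^2(U)}+\|f'\|$.
We have
\begin{equation*}
  \|y\|_{L^2(\Gamma)}\lesssim\|b\|+\theta^{1/2}\alpha,\qquad
  \|x_\Gamma\|\lesssim\theta^{-1/2}(\alpha+\beta),\qquad
  \alpha^2\lesssim\beta^2+\|x_\Gamma\|\,\|b\|.
\end{equation*}
The first estimate is the approximation property of piecewise constants for
$y|_\Gamma\in H^{1/2}(\Gamma)$.
For the second, we test (\ref{eq:discrete}) with a sum of disjoint bumps of
radius $\sim\theta$ and height $\bar\mu|_{\Gamma_i}$ at the points $p_i$.
Its $H^1$ norm is $\lesssim\theta^{-1/2}\|x_\Gamma\|$, and its pairing with
$\mu$ is $\gtrsim\|x_\Gamma\|^2$.
For the third, we test with $\eta^2\bar y$ as in Lemma~\ref{le:farfield}.
Combining the three estimates gives
\begin{equation}\label{eq:trace}
  \alpha\lesssim\beta+\theta^{-1/2}\|b\|,\qquad
  \|y\|_{L^2(\Gamma)}\lesssim\|b\|+\theta^{1/2}\beta.
\end{equation}
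For $F$ and $v$ as in Lemma~\ref{le:continuous}, Green's formula yields
\begin{equation*}
  \int yF=\int f'v-\int_\Gamma y\,(\partial_nv_++\partial_nv_-).
\end{equation*}
By (\ref{eq:continuous}) and (\ref{eq:trace}), we obtain
$\|y\|_{L^2(U)}\lel\rho\,(\|f\|+\|b\|+\theta^{1/2}\|y\|_{L^2(U)})$.
Our condition on $\theta$ lets us absorb the last term, so
\begin{equation}\label{eq:stable}
  \|y\|_{L^2(U)}\lel\rho\,(\|f\|+\|b\|).
\end{equation}
The bound for $x_\Gamma$ and $\|x_V\|\leq\|y\|_{L^2(U)}+\|b\|$ now show that
$A$ is $\Lambda$-stable with $\Lambda\lel1/\theta$.
If $Q,\Lambda\leq\kappa$, Theorem~\ref{th:precond} applies.
Otherwise $\kappa\lel\theta^{-3}$, and Gaussian elimination stays within the
bound.

For the plane wave, we have $\|b\|\lesssim\kappa$, and (\ref{eq:stable})
gives $\|u_h\|_{L^2(U)}\lel\rho\kappa$.
The field $u_h$ satisfies (\ref{eq:discrete}) with $f'=0$ and has mean zero
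on each element.
The proof of (\ref{eq:trace}) was local, so
$\|u_h\|_{L^2(\Gamma)}\lel\theta^{1/2}\rho\kappa$.
In $\Omega_+$, the error $u_h-u$ is an outgoing solution with trace
$u_h|_\Gamma$.
Green's formula and (\ref{eq:exterior}) bound its norm in
$L^2(\Omega_+\cap B)$ by $\lel\rho^2\theta^{1/2}\kappa^{3/2}$.
Undoing the scaling removes the factor $\kappa^{3/2}$.
\end{proof}

\begin{remark}[Asymptotic complexity]
If $\rho$ is bounded by a power of $\log\kappa$, we can take $1/\theta$ to be
a power of $\log\kappa$.
Theorem~\ref{th:piecewise} then solves a system of dimension $n$ in
$\mathcal{O}(n\log^Cn)$ operations, including the setup.
For star-shaped polyhedra, this replaces the exponent $5/4$ that results from
\cite{GAMUSP19} by one.
\end{remark}

\begin{remark}[Limitations]
The exponents $C$ have not been optimized and are large, so the results are
asymptotic and make no claim about practical run-times or rounding errors.
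The work is polynomial in the reciprocal of the discretization error; only
the linear systems are solved to high accuracy at logarithmic cost.
Theorem~\ref{th:lipschitz} controls the far field only, and its algorithm
does not detect whether $k$ is exceptional.
We do not know whether Lemma~\ref{le:concentration} holds for all Lipschitz
surfaces.
It is the only step in Section~\ref{se:piecewise} that uses piecewise
smoothness.
\end{remark}

\end{document}
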